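\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\def\AA{{\mathbf A}}
\def\FF{{\mathbf F}}
\def\GG{{\mathbf G}}
\def\NN{{\mathbf N}}
\def\QQ{{\mathbf Q}}
\def\ZZ{{\mathbf Z}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Crystalline cohomology of crepant resolutions]
{Crystalline cohomology of crepant resolutions and minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}


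\maketitle

\setcounter{section}{-1}
\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let
$W$ be its ring of Witt vectors. Let $X$ and $Y$ be smooth connected
projective varieties of dimension $n$ over $k$. A birational map
$X\dashrightarrow Y$ is called a $K$-equivalence if the pull-backs of
$\omega_X$ and $\omega_Y$ to the normalization of its graph coincide as
sheaves of rational $n$-forms. The basic examples are flops, the map
between two crepant resolutions of a singular variety, and birational maps
between Calabi-Yau varieties or, more generally, between smooth minimal
models.

Over the complex numbers, Batyrev \cite{Ba} proved that birational
Calabi-Yau varieties have the same Betti numbers, and Kontsevich \cite{Ko}
(see \cite{D-L}) that $K$-equivalent varieties have the same Hodge numbers.
Wang \cite{Wa} conjectured that their motives are isomorphic. Kontsevich's
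proof has two steps. Integration on arc spaces shows that $X$ and $Y$ have
the same class in a completed Grothendieck ring of varieties, and mixed
Hodge theory shows that Hodge numbers depend only on this class. In
characteristic $p$ the first step remains valid. The second is not known,
and de Fernex and Mere \cite{dF-M} raised the question whether the
conclusion holds.

The groups $H^i(X,\cO_X)$ are birational invariants, by Chatzistamatiou and
R\"ulling \cite{C-R}. Annala, Satriano and Sundbo \cite{A-S-S} showed
recently that a weak form of resolution of singularities would imply the
invariance under $K$-equivalence of the Hodge numbers, the de Rham numbers
and the $W$-modules $H^m_{\rm crys}(X/W)$. Unconditionally, they proved
that birational Calabi-Yau varieties of dimension at most four have the
same Hodge numbers.

\bigskip

We settle the question for crepant resolutions, flops and minimal models,
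in every dimension and for every $p$, without using resolution. We assume
that the $K$-equivalence is defined over a projective variety $B$ over
which $K_X$ or $-K_X$ is nef. Under this hypothesis we prove in Theorem
2.1.1 that there are isomorphisms
$$
H^m_{\rm crys}(X/W)\simeq H^m_{\rm crys}(Y/W),
$$
torsion included, which commute with Frobenius, and that the Hodge and de
Rham numbers agree. All of this is deduced from the existence of a square
matrix of algebraic correspondences from $X$ to $Y$ which is invertible on
Hodge cohomology. The nefness hypothesis is used only in Lemma 3.1.1. We do
not know how to remove it, so the question of \cite{dF-M} is not settled
here for arbitrary $K$-equivalences.

The difficulty is that the arc spaces of $X$ and $Y$ are matched along
singular pieces, for which no additive and finite dimensional Hodge
cohomology is known to exist. We work instead on the loop space of a torus
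torsor. This space has two stratifications indexed by a lattice, one by
affine bundles over $X$ and the other by affine bundles over $Y$. Koszul
complexes allow us to cut out a large box of strata with finite dimensional
cohomology. They introduce errors, but only along the boundary of the box,
and these become negligible as the box grows.

\bigskip

The paper is arranged as follows. Section 1 collects facts on residue
complexes and on de Rham-Witt cohomology. In section 2 we state the theorem
and construct a residue complex on the loop space. The charts we use come
from Drinfeld's proof of the Grinberg-Kazhdan theorem \cite{Dr} (see also
\cite{Bo}, \cite{Ng}), and the computation of their dimension is a form of
the change of variables formula of \cite{Ko} and \cite{D-L}. On a single
stratum our complex is a variant of the one by which Kapranov and Vasserot
\cite{K-V} describe the chiral de Rham complex of \cite{M-S-V}. The idea of
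reading one complex on a loop space in two ways appears, in symplectic
form, in McLean's work on complex Calabi-Yau manifolds \cite{Mc}, and the
picture of the strata goes back to Givental \cite{Gi}. Section 3 introduces
the Koszul complexes and shows that the classes coming from the strata over
$X$ are almost independent. In section 4 we express these classes through
the strata over $Y$ by means of algebraic cycles, and conclude.

\section{Residue complexes}
\subsection{Schemes of finite type}
We recall material from \cite{Ha}, \cite{Co} and \cite{Ye} \S 5. Let
$\Sigma$ be a scheme of finite type over $k$ and let $\cK_\Sigma$ be its
residue complex. We set
$$
C_{a,b}(\Sigma)=\Hom(\Omega^b_\Sigma,\cK_\Sigma^{-a}),
$$
with the differential $\partial:C_{a,b}\to C_{a-1,b}$ induced by that of
$\cK_\Sigma$. The exterior derivative will not be used, so $\partial$
commutes with multiplication by regular forms. We suppress the usual signs.
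The total space $C(\Sigma)$, whose elements we call chains, is the direct
sum over the points $z$ of $\Sigma$ of $\cO_{\Sigma,z}$-modules
$C_z(\Sigma)$, with $a$ equal to the dimension of $\overline{\{z\}}$. We
shall use the following properties.

\begin{enumerate}
\item A proper morphism induces a morphism of complexes, the trace. For a
closed immersion it is injective. The module $C_z(\Sigma)$ is the union of
the $C_z(\Sigma')$, for $\Sigma'$ an infinitesimal neighbourhood of
$\overline{\{z\}}$.
\item A smooth morphism $f:\Sigma'\to\Sigma$ of relative dimension $r$
induces a morphism of complexes
$f^*:C_{a,b}(\Sigma)\to C_{a+r,b+r}(\Sigma')$, through the projection
$\Omega^{b+r}_{\Sigma'}\to f^*\Omega^b_\Sigma\otimes\omega_f$. It maps
$C_z$ injectively to $C_{z'}$ for every generic point $z'$ of $f^{-1}(z)$.
These pull-backs are transitive and commute with traces under base change.
\item If $\Sigma$ is smooth of dimension $D$, then
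$C_{D-\bullet,D-j}(\Sigma)$ is the complex of sections of the Cousin
resolution of $\Omega^j_\Sigma$.
\item A point $z$ of dimension $a$ has a fundamental class
$[z]\in C_{a,a}$, given by $\Omega^a_\Sigma\to\Omega^a_{k(z)}$. We have
$\partial[z]=0$, and $\partial(\dlog f\cdot[z])=[{\rm div}\,f]$ for $f$ in
$k(z)^\times$. Fundamental classes are compatible with traces and smooth
pull-backs. On smooth schemes they define the cycle classes in Hodge
cohomology with supports, which respect intersection products
(\cite{C-R} \S 3.1).
\item Let $F^\circ$ be a smooth open subscheme of a scheme $F$ of finite
type. The pull-back to $\Sigma\times F^\circ$, followed by extension by
zero, is a morphism of complexes $C(\Sigma)\to C(\Sigma\times F)$. Indeed,
it is the exterior product with the fundamental class of the closure of
$F^\circ$. We write it $\kappa\mapsto\kappa\times[F^\circ]$.
\end{enumerate}

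\subsection{Placid schemes}
By a {\it constructible subscheme} we mean a quasi-compact locally closed
subscheme of finite presentation. A point is {\it finite} if it is the
generic point of an irreducible constructible subscheme. We call a scheme
{\it placid} if it is locally isomorphic to $\Sigma\times\AA^\infty$ with
$\Sigma$ of finite type, and we call the schemes $\Sigma\times\AA^l$ its
levels. A constructible subscheme of a placid scheme comes locally from
some level, hence is placid.

A morphism of placid schemes is {\it smooth} if, locally, its composite
with the projection to each level of the target is formally smooth. This
composite then factors through a smooth morphism from some level of the
source. Isomorphisms are smooth in this sense. Therefore the direct limit
of the complexes $C(\Sigma\times\AA^l)$ under pull-back does not depend on
the presentation. We obtain for each placid scheme $V$ a complex
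$C(V)=\bigoplus_z C_z(V)$, the sum being over finite points, and (1)-(5)
pass to the limit.

To grade $C(V)$ one chooses a {\it normalization}, that is a locally
constant integer $D+l$ on each level $\Sigma\times\AA^l$, and one sets
$C^{i,j}=C_{D+l-i,\,D+l-j}$. The index $i$ of $C_z$ is called the
codimension of $z$. When $V$ is a nilpotent thickening of a smooth placid
scheme, the standard normalization is given by the dimension of the levels.

We denote by $\cL(X)$ the scheme of arcs on $X$.

\begin{lem}
Let $\cI$ be a non zero ideal on a smooth connected variety $X$. The order
of $\cI$ is finite at every finite point of $\cL(X)$, and is bounded on the
finite points of bounded codimension.
\end{lem}

\begin{proof}
If $g$ is a non zero power series in local coordinates, then
$g(\gamma+t^m\xi)\neq0$ for a generic constant vector $\xi$. So the arcs
with a given jet do not all annihilate $\cI$, which is the first assertion.
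The closed sets $\{\ord\cI\geq m\}$ decrease. If their codimension were
eventually constant, they would have a common irreducible component,
contradicting the first assertion.
\end{proof}

\subsection{De Rham-Witt cohomology}
Let $\cR$ be the Raynaud ring. For $X$ smooth and projective,
$R\Gamma(X,W\Omega_X^\bullet)$ is an object of $D^b_c(\cR)$ \cite{I-R}. Its
associated simple complex computes crystalline cohomology with its
Frobenius, and the reduction of that complex modulo $p$ computes de Rham
cohomology. The functor $\cR_1\otimes^L_\cR-$ sends it to Hodge cohomology
and detects isomorphisms (\cite{I-R}, \cite{E}). By Ekedahl's duality and
K\"unneth theorems \cite{E} and the cycle classes of Gros \cite{Gr}, a
correspondence $\alpha\in{\rm CH}^n(X\times Y)$ induces a morphism
$R\Gamma(X,W\Omega_X^\bullet)\to R\Gamma(Y,W\Omega_Y^\bullet)$, which gives
on Hodge cohomology the usual maps
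$$
\alpha_*:H^i(X,\Omega^j_X)\longrightarrow H^i(Y,\Omega^j_Y).
$$
Hence a matrix of correspondences which is invertible on Hodge cohomology
induces an isomorphism in $D^b_c(\cR)$.

\section{The residue complex of the loop space}
\subsection{Statement of the result}
Let $X\to B$ and $Y\to B$ be morphisms to a projective variety, which may
be a point.

\begin{theorem}
Let $X\dashrightarrow Y$ be a $K$-equivalence over $B$ between smooth
connected projective varieties of dimension $n$. Assume that $K_X$ or
$-K_X$ is nef over $B$.
\begin{enumerate}
\item[(1)] For some $r\geq1$ there is an $r\times r$ matrix with entries in
${\rm CH}^n(X\times Y)$ which induces isomorphisms
$H^i(X,\Omega^j_X)^r\simeq H^i(Y,\Omega^j_Y)^r$ for all $i$ and $j$.
\item[(2)] The varieties $X$ and $Y$ have the same Hodge and de Rham
numbers. For every $m$ there is an isomorphism of $W$-modules
$H^m_{\rm crys}(X/W)\simeq H^m_{\rm crys}(Y/W)$ commuting with Frobenius.
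\end{enumerate}
\end{theorem}

The hypothesis is symmetric in $X$ and $Y$, since nefness can be tested on
the graph.

\begin{cor}
The conclusions of Theorem 2.1.1 hold for smooth projective varieties which
are birational over $B$ and whose canonical classes are both nef over $B$.
In particular they hold for two projective crepant resolutions of a normal
projective $\QQ$-Gorenstein variety, for two smooth projective varieties
related by a flop, and for birational smooth projective minimal models,
such as Calabi-Yau varieties.
\end{cor}

\begin{proof}
Let $\Delta$ be the pull-back of $K_X$ minus the pull-back of $K_Y$ on the
normalized graph. Then $-\Delta$ is nef over $X$, and the image of $\Delta$
in $X$ is effective because $Y$ is smooth. The negativity lemma
(\cite{K-M} 3.39), which holds in any characteristic, gives $\Delta\geq0$.
By symmetry $\Delta=0$.
\end{proof}

The proof of Theorem 2.1.1 occupies the rest of the paper.

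\subsection{Loops and strata}
A $K$-equivalence is \'etale wherever it is defined, and so is its inverse.
Hence $X$ and $Y$ have a common open subset $U$ whose two complements have
codimension at least $2$, and we may identify line bundles and their
sections on $X$, $U$ and $Y$. Let $L_1$ be very ample on $X$, let $L_2$ be
very ample on $Y$, let $L_3$ be the canonical bundle, and let $L_4$ be the
pull-back of a very ample bundle on $B$. For $w$ in $\ZZ^4$ we set
$L^w=\bigotimes L_a^{w_a}$. We fix $\ell\geq1$ such that
$$
L_1,\ L_1^\ell L_2,\ L_1^\ell L_3,\ L_1^\ell L_4,
\qquad\hbox{\it resp.}\qquad
L_2,\ L_2^\ell L_1,\ L_2^\ell L_3,\ L_2^\ell L_4,
$$
are very ample on $X$, {\it resp.} on $Y$. Each list corresponds to a basis
of $\ZZ^4$.

Let $T=\GG_m^4$, and let $\widetilde X$, $\widetilde U$, $\widetilde Y$ be
the $T$-torsors $\Spec\bigoplus_wL^w$ over $X$, $U$, $Y$. They have
dimension $\nu=n+4$ and the same ring of global functions, the functions of
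weight $w$ being the sections of $L^w$. Let $Z$ be the spectrum of a
finitely generated graded subalgebra containing the sections of $L_4$ and
of the eight bundles above. One more condition will be put on $Z$ in 3.1.
If $s$ is a product of four sections, one of each bundle of the first list,
then $\widetilde X_s$ is affine with ring $\cO(Z)[1/s]$. So $\widetilde X$
is open in $Z$, and likewise $\widetilde Y$. We set
$Z^\circ=\widetilde X\cup\widetilde Y$. Since $L_3$ is the canonical
bundle, the smooth variety $Z^\circ$ carries a nowhere vanishing
$\nu$-form $\theta$ of weight $(0,0,-1,0)$.

We fix homogeneous generators of $\cO(Z)$, and a separating transcendence
basis $x=(x_1,\dots,x_\nu)$ among them. We choose a homogeneous $h\neq0$ in
$\cO(Z)$ such that $A=\{h\neq0\}$ lies in $\widetilde U$ and
$x:A\to\AA^\nu$ is \'etale. Let $\mu$ be the degree of a polynomial
expressing $h$ in the generators.

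For $M\geq0$, consider the affine scheme whose $R$-points are the loops
$\gamma\in Z(R((t)))$ on which all generators have a pole of order at most
$M$. For $f$ in $\cO(Z)$ we write $f(\gamma)=\sum f_m(\gamma)t^m$ and call
the functions $f_m$ the {\it modes} of $f$. On the open subset where four
modes whose weights form a basis of $\ZZ^4$ do not vanish, the action of
$T$ is a locally trivial torsor. We denote the quotient by $S_M$. Modes are
sections of line bundles $\cO(w)$ on $S_M$, and $S_M\subset S_{M+1}$ is a
closed immersion of finite presentation. The group $k^\times$ acts by the
{\it rotations} $t\mapsto\lambda t$. We only consider points of $S_M$ at
which $h(\gamma)\neq0$, and we call $\ord_th(\gamma)$ their {\it order}.

For such a point there is a unique cocharacter $d^X\in\ZZ^4$ such that
$t^{-d^X}\gamma$ is an arc on $\widetilde X$, because $X$ is proper. We
define $d^Y$ in the same way. The bundles $L_3$ and $L_4$ have the same
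pull-backs from $X$ and from $Y$ to the normalized graph, so
$$
d_3^X=d_3^Y\qquad\hbox{and}\qquad d_4^X=d_4^Y.
$$
We write $d_3$ and $d_4$ for these integers. If $L^w$ is generated on $X$
by sections belonging to $\cO(Z)$, then $\langle w,d^X\rangle$ is the least
order of these sections on $\gamma$. This function is therefore
{\it monotone}, by which we mean that it does not decrease under
specialization. The same holds for $Y$.

For $d$ in $\ZZ^4$ we set
$$
X_d=t^d\cL(\widetilde X)/T,\qquad Y_d=t^d\cL(\widetilde Y)/T.
$$
These {\it strata} are limits of affine bundles over $X$ and $Y$. By Lemma
1.2.1 their finite points have finite order.

\begin{lem}
For $M$ large, $X_d$ is a constructible subscheme of $S_M$. Let $V$ be an
affine open subset of $X$ with \'etale coordinates and a trivialization of
$\widetilde X$. Over $V$, the union of the infinitesimal neighbourhoods of
$X_d$ in all the $S_M$ is
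$$
V\times\Spec k[q_{a,m}]_{m>0}\times{\rm Spf}\,k[[q_{a,m}]]_{m<0},
\qquad 1\leq a\leq\nu,
$$
where the last factor is the union of its finite subschemes defined by
monomials, and $q_{a,m}$ has weight $m$ under rotations. In particular,
constructible subschemes of $S_M$ supported in $X_d$ are placid. The same
holds for $Y_d$.
\end{lem}

\begin{proof}
The stratum is defined by two conditions on the sections of each bundle
$L^w$ of the first list: their modes of index less than
$\langle w,d\rangle$ vanish, and their modes of index $\langle w,d\rangle$
generate the unit ideal. This proves the first assertion.

After translation by $t^{-d}$, the union of the neighbourhoods parametrizes
the loops on $V\times T$ which are arcs modulo a nilpotent ideal. Let
$q_1,\dots,q_\nu$ be the coordinates of $V$ and $T$. Since they are
\'etale, such a loop amounts to $\nu$ Laurent series $\sum q_{a,m}t^m$ with
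nilpotent polar coefficients, together with a point of $V\times T$ above
their constant terms (cf. \cite{K-V}). Dividing by $T$ gives the formula.
Each neighbourhood in a given $S_M$ is defined by finitely many equations
in $V\times\AA^\infty\times F$, with $F$ finite, whence the placidity.
\end{proof}

Let $z$ be a finite point of some $S_M$. Every constructible subscheme
with generic point $z$ has a dense open subscheme which is supported in one
stratum of each kind. We set
$$
C_z=\varinjlim C_z(V),
$$
where $V$ runs over such subschemes, for all $M$. Thus
$\bigoplus_{z\in X_d}C_z$ is the direct limit of the residue complexes of
the infinitesimal neighbourhoods of $X_d$, and similarly for $Y_d$. We
bigrade $C_z$ by subtracting $(d_3,d_3)$ from the bidegree given by the
standard normalization of the stratum $X_d$ containing $z$.

\subsection{Charts}
The schemes $S_M$ need not be placid. In order to define residues from one
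stratum to another, we keep track of the zeros of $h(\gamma)$ away from
$t=0$.

For $e\geq-\mu M$, let $P\in t^{-\mu M}R[t]$ have leading term $t^e$. Set
$\Pi=t^{\mu M+1}P$, which is a monic polynomial of degree
$\delta=e+\mu M+1$, and let $\Lambda$ be the $\Pi$-adic completion of
$R[t]$. Consider the pairs $(P,\gamma)$, with $\gamma$ in
$Z(\Lambda[t^{-1}])$, such that all generators take values in
$t^{-M}\Lambda$ and $h(\gamma)\in P\Lambda^\times$. By $\Pi$-adic expansion
they are the $R$-points of an affine scheme. We denote by $\cM_{e,M}$ its
quotient by $T$. Expansion at $t=0$ gives a morphism
$$
\pi_e:\cM_{e,M}\longrightarrow S_M,
$$
whose image consists of points of order at most $e$. The scheme $\cM_{e,M}$
is the inverse image of $S_M$ in $\cM_{e,M+1}$.

Similarly, let $\cF_a$ be the scheme of pairs $(P,\gamma)$, where $P$ is a
monic polynomial of degree $a$ and $\gamma$ is a point of $Z$ in the
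$P$-adic completion of $R[t]$ such that $h(\gamma)$ is $P$ times a unit.
Let $\cF_a^\circ$ be the open subscheme where $\gamma$ maps into $Z^\circ$.

\begin{lem}
The schemes $\cM_{e,M}$ and $\cF_a$ are placid.
\end{lem}

\begin{proof}
Embed $A$ in an affine space with coordinates $(x,y)$, where $y$ consists
of the remaining generators and $1/h$, and let $I$ be its ideal. Since $x$
is \'etale, there is a tuple $f$ of elements of $I$ such that
$\partial f/\partial y$ is the identity matrix modulo $I$. Then
$I=(f)+I^2$, so $(1-g)I\subset(f)$ for some $g$ in $I$.

The coordinates $(x,y)$ of a pair $(P,\gamma)$ lie in $\Pi^{-M-1}\Lambda$.
By Taylor's formula there is an integer $s$, independent of $R$ and of the
pair, such that the following holds for all large $l$.
\begin{enumerate}
\item[a)] If $y'\equiv y$ modulo $\Pi^l$, then $y'-f(x,y')\equiv y$ modulo
$\Pi^{2l-s}$.
\item[b)] For $\xi$ in $t^{-M}\Pi^l\Lambda^\nu$, the map
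$y'\mapsto y'-f(x+\xi,y')$ is a contraction of the set of $y'$ congruent to
$y$ modulo $\Pi^{l-s}$.
\end{enumerate}
At the fixed point in b) the function $1-g$ is a unit, so we get a point of
$A$ lying over $x+\xi$. It is congruent to $\gamma$ modulo a high power of
$\Pi$, so together with $P$ it is again a pair of the required kind. By
uniqueness of the fixed point, this defines an action of
$t^{-M}\Pi^l\Lambda^\nu$ which lifts the translations of $x$.

The scheme of pairs is therefore $\Sigma_l\times\AA^\infty$, where
$\Sigma_l$ is the closed subscheme on which the $t^Mx_a$ are polynomials of
degree less than $l\delta$. By a), all $\Pi$-adic digits of $y$ are, on
$\Sigma_l$, polynomials in finitely many of them and in the coefficients of
$P$ and $x$. So $\Sigma_l$ is of finite type. The $x_a$ being homogeneous,
$T$ preserves $\Sigma_l$ and acts linearly on $\AA^\infty$. For $l$ large
its action on $\Sigma_l$ is a locally trivial torsor, so the quotient is
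placid. For $\cF_a$ the proof is the same, with $\Pi=P$ and $M=0$.
\end{proof}

For a constructible subscheme $V$ of $S_M$, we denote by $V^\flat$ the set
of points of $\pi_e^{-1}(V)$ at which $\gamma$ maps all non zero roots of
$P$ into $Z^\circ$.

\begin{lem}
Let $V$ be a constructible subscheme of $S_M$.
\begin{enumerate}
\item[(1)] If all points of $V$ have order $e$, then $\pi_e^{-1}(V)\to V$
is an isomorphism.
\item[(2)] If $V$ is supported in a stratum, then $V^\flat$ is open in
$\pi_e^{-1}(V)$ and $V^\flat\to V$ is smooth. The scheme $\cF_a^\circ$ is
also smooth.
\item[(3)] There is a normalization of $\cM_{e,M}$ for which $X_d^\flat$
and $Y_d^\flat$ have pure codimension $-d_3$, for all strata contained in
$S_M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On an $R$-point of $V$, the coefficient of $t^e$ in $h(\gamma)$ is a
unit and the previous ones are nilpotent. By Weierstrass preparation there
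is exactly one possible $P$. It is congruent to $t^e$ modulo nilpotents, so
$\Lambda=R[[t]]$.

(2) Above $X_d$ or $Y_d$, the loop $\gamma'=t^{-d}\gamma$ belongs to
$Z(\Lambda)$ and maps $t=0$ into $Z^\circ$. The condition defining
$V^\flat$ says that $\gamma'$ maps the finite $R$-scheme $\Pi=0$ into
$Z^\circ$. It is open, and it implies that $\gamma$ maps all of
$\Spec\Lambda[t^{-1}]$ into $Z^\circ$.

Let $J\subset R$ be an ideal of square zero, let $(\bar P,\bar\gamma)$ be
an $R/J$-point of $V^\flat$, and suppose given a lifting to $R$ of its
image in some level of $V$. Extend this to a lifting $\gamma_0\in V(R)$ of
the expansion of $\bar\gamma$. Lift $\bar P$ arbitrarily to $P_1$, with
corresponding ring $\Lambda$, and lift $\bar\gamma$ to
$\gamma_1\in Z^\circ(\Lambda[t^{-1}])$ by smoothness. The expansion of
$\gamma_1$ differs from $\gamma_0$ by an element of
$\bar\gamma^*T_{Z^\circ}\otimes J((t))$. As $J[t,t^{-1}]$ is dense in
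$J((t))$, we may correct $\gamma_1$ so that its expansion agrees with
$\gamma_0$ to any given order. The equations of $V$ and the coordinates of
the given level involve finitely many modes. So we may assume that the
expansion of $\gamma_1$ lies in $V$ and has the prescribed image. Finally,
division by the monic polynomial $t^{\mu M}P_1$ gives a unique
$P\equiv P_1$ modulo $J$ with $h(\gamma_1)\in P\Lambda^\times$, and
replacing $P_1$ by $P$ does not change $\Lambda$. This proves smoothness.
The same lifting and division apply to $\cF_a^\circ$.

(3) Write $dx_1\wedge\dots\wedge dx_\nu=\Theta\cdot\theta$, with $\Theta$ a
unit on $A$. At a geometric point of $\cM_{e,M}$, let $\deg\Theta(\gamma)$
be the sum of the orders of $\Theta(\gamma)$ at the roots of $\Pi$. For $s$
large, the degrees of $\Pi^s\Theta(\gamma)$ and of
$\Pi^s\Theta(\gamma)^{-1}$ are upper semicontinuous and have constant sum.
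Hence $\deg\Theta(\gamma)$ is locally constant.

Before division by $T$, the tangent space to $X_d^\flat$ at a $k$-point is
the free $\Lambda$-module $\gamma'^*T_{Z^\circ}$, since a deformation of
$\gamma'$ determines that of $P$. The differential of $x\circ t^d$ embeds
it in $\Lambda[\Pi^{-1}]^\nu$. Its determinant with respect to $\theta$ is
$t^{-d_3}\Theta(\gamma)$, by the weight of $\theta$. For $l$ large we
divide by the translations $t^{-M}\Pi^l\Lambda^\nu$ and by $T$, and find
that the level of $X_d^\flat$ in $\Sigma_l/T$ is smooth of dimension
$$
\bigl(\nu(l\delta-M)-\deg\Theta(\gamma)-4\bigr)+d_3.
$$
The same computation applies to $Y_d^\flat$. The expression in parentheses
is the required normalization.
\end{proof}

\subsection{The differential}
Let $C^{\leq e}$ be the direct sum of the $C_z$ over the finite points of
order at most $e$. For $\kappa\in C_z(V)$, with $V\subset S_M$ supported in
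a stratum, we define $\pi_e^*\kappa\in C(\cM_{e,M})$ by pulling back to
$V^\flat$ and extending by zero. By 1.1 (2) this does not depend on $V$ and
is compatible with increasing $M$. If $z$ has order $e$, Lemma 2.3.2 (1)
shows that $\pi_e^*$ identifies $C_z$ with the summand of
$\varinjlim_MC(\cM_{e,M})$ at the unique point above $z$. The points so
obtained are all the finite points of the {\it central fibre} $P=t^e$.

By Lemma 2.3.2 (3), applied with $M$ large, $\pi_e^*$ preserves bidegrees.
It also follows that the bigrading of $C_z$ would be the same if it were
defined by means of $Y$.

\begin{prop}
There are unique differentials $\partial$ of bidegree $(1,0)$ on the spaces
$C^{\leq e}$, compatible with the projections $C^{\leq e}\to C^{\leq e-1}$,
such that $\pi_e^*\partial=\partial\pi_e^*$. They have the following
properties.
\begin{enumerate}
\item[(1)] The boundary of an element of $C_z$ is supported on
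specializations of $z$.
\item[(2)] The components of $\partial$ between points of one stratum
$X_d$ or $Y_d$ are those of the residue complexes of its infinitesimal
neighbourhoods.
\item[(3)] We have $\partial[z]=0$, and $\partial(\dlog f\cdot[z])$ is an
$\FF_p$-linear combination of fundamental classes for $f$ in $k(z)^\times$.
\end{enumerate}
\end{prop}

\begin{proof}
The part of order $e$ of $\partial\kappa$ must be the part of
$\partial\pi_e^*\kappa$ on the central fibre. We take this as its
definition. So the chain
$$
\varepsilon_e=\partial\pi_e^*\kappa-\pi_e^*\partial\kappa
$$
has no component on the central fibre, and we have to show that it is zero.

Consider a finite point of $\cM_{e,M}$. At this point $P=t^{e'}P_2$, with
$P_2$ a polynomial such that $P_2(0)\neq0$. Let $\cM'$ be the scheme of
quadruples $(P_1,\gamma_1,P_2,\gamma_2)$ modulo $T$, where $(P_1,\gamma_1)$
is a pair defining a point of $\cM_{e',M}$, the pair $(P_2,\gamma_2)$
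belongs to $\cF_{e-e'}$, and $P_2$ is prime to $t^{\mu M+1}P_1$. Locally
$\cM'$ is open in $\cM_{e',M}\times\cF_{e-e'}$. The completion along a
product of coprime polynomials is the product of the two completions, and
multiplication of coprime monic polynomials is \'etale. Hence there is an
\'etale morphism $\cM'\to\cM_{e,M}$, and our point lifts to a point above
the central fibre of $\cM_{e',M}$.

On $\cM'$ the map $\pi_e$ is the composite of the first projection and
$\pi_{e'}$, and the sets $V^\flat$ become products with
$\cF^\circ_{e-e'}$. So for every chain $\kappa'$, the pull-back of
$\pi_e^*\kappa'$ to $\cM'$ is $\pi_{e'}^*\kappa'\times[\cF^\circ_{e-e'}]$.
By 1.1 (5), the pull-back of $\varepsilon_e$ is
$\varepsilon_{e'}\times[\cF^\circ_{e-e'}]$. This has no component above the
central fibre of $\cM_{e',M}$, so $\varepsilon_e$ vanishes at our point.

We deduce $\pi_e^*\partial^2=0$ for all $e$, whence $\partial^2=0$.
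Assertion (1) is clear. Assertion (2) holds because $V^\flat\to V$ is
smooth and $V^\flat$ contains the points of the central fibre above $V$.
Assertion (3) follows from 1.1 (4) applied in the charts.
\end{proof}

The construction commutes with rotations. It can be twisted by the line
bundles $\cO(w)$, and then $\partial$ commutes with multiplication by
modes. It also applies without change when all schemes are multiplied by a
smooth projective variety $Q$. The chains then form a complex of sheaves on
$Q$, on which $\Omega_Q^\bullet$ acts. These sheaves are flasque, being
direct sums indexed by points. The trace along $Q$ commutes with each
$\pi_e^*$, hence with $\partial$.

\section{Koszul complexes}
\subsection{}
We set $c=n+3$ and $v=(v_1,v_2)=(d_1^X,d_2^Y)$. Both components of $v$ are
monotone. The difference $v_2-d_2^X$ is the order of the base ideal of
$L_2$ on $X$, and $v_1-d_1^Y$ is the order of the base ideal of $L_1$ on
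$Y$. By Lemma 1.2.1 there is an integer $c_0$ such that
$$
0\leq v_2-d_2^X\leq c_0,\qquad 0\leq v_1-d_1^Y\leq c_0
$$
at all finite points with $d_3=0$ and of codimension at most $c$. This
constant, like all those below, is independent of $Z$. From now on we write
$d=(d_1,d_2)$ for $(d_1,d_2,0,0)$.

Let $N_1$ and $N_2$ be large integers, and set
$\rho=(\ell+1)(N_1+N_2+c_0)$. Let $E'$ be the set of finite points such
that
$$
d_3=d_4=0,\qquad v\geq0,\qquad d_1^X\leq\rho,\qquad
\ell d_1^X+d_2^X\leq\rho.
$$

\begin{lem}
We may choose $Z$ so that every finite point which is a specialization of
a point of $E'$, and which specializes to a point of $E'$, belongs to $E'$.
\end{lem}

\begin{proof}
By hypothesis, $L_1L_3^{\pm(\rho+1)}$ is ample over $B$ for one choice of
sign. So there is a very ample bundle on $X$ whose weight is a positive
multiple of $(1,0,\pm(\rho+1),m)$ for some $m$. We add its sections to
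$\cO(Z)$. Let $z$ be a point as in the statement. All the functions used to
define $E'$ are monotone except $d_3$, so it is enough to see that
$d_3(z)=0$. On the locus $d_4=0$ the function $v_1\pm(\rho+1)d_3$ is now
monotone. Its value at $z$ therefore lies in $[0,\rho]$, as does $v_1(z)$,
and this forces $d_3(z)=0$.
\end{proof}

We fix such a $Z$. Let $E$ be the set of points of $E'$ of codimension at
most $c$. It meets finitely many strata, and its points have bounded order
by Lemma 1.2.1. By Lemma 3.1.1 and Proposition 2.4.1, the chains on $E$
form a complex, which is a subquotient of $C^{\leq e}$ for $e$ large. Let
$$
\square=\{d\in\ZZ^2\bigm|0\leq d_1<N_1,\ 0\leq d_2<N_2\}.
$$
For $d$ in $\square$, all points of codimension at most $c$ of $X_d$ and of
$Y_d$ belong to $E$.

We now fix $j$, and bases of $H^0(L_1)$ and $H^0(L_2)$. For $u$ in $\NN^2$,
let $I(u)$ be the set of symbols $f_m$, where $f$ belongs to the basis of
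$H^0(L_a)$ and $m<u_a$, for $a=1,2$. The common zero locus of these modes
is $\{v\geq u\}$. For a finite subset $J$ of $I(u)$, let $w_J$ be the sum
of the weights of its elements and $m_J$ the sum of their indices. Let
$K_u^J$ be the space of chains of bidegree $(\bullet,j)$ on
$E\cap\{v\geq u\}$, twisted by $\cO(w_J)$, on which rotations act by
$\lambda^{m_J}$. We set
$$
K_u=\bigoplus_JK_u^J[-|J|],
$$
the differential being the sum of $\partial$ and of the Koszul
differential, which is made of the multiplications
$f_m:K_u^J\to K_u^{J\cup\{f_m\}}$. A given chain is killed by almost all
modes in $I(u)$, so this is well defined.

For $u'\geq u$ there is a morphism $K_{u'}\to K_u$, given by the inclusion
of supports when $J\subset I(u)$, and by zero otherwise. We denote by $\cN$
the total complex of
$$
K_{(N_1,N_2)}\longrightarrow K_{(N_1,0)}\oplus K_{(0,N_2)}
\longrightarrow K_{(0,0)},
$$
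the last term being unshifted.

\subsection{Cohomology of a stratum}
Let $K_u(d)$ and $\cN(d)$ be the complexes defined in the same way, with
$E$ replaced by the set of all finite points of $X_d$. They do not depend
on $Z$, by Lemma 2.2.1 and Proposition 2.4.1 (2).

\begin{lem}
There is a constant $c_1$ with the following properties.
\begin{enumerate}
\item[(1)] If $d_1<u_1$, then $K_u(d)=0$. If $d_2<u_2-c_0$, then $K_u(d)$
vanishes in degrees at most $c$. In all other cases the total cohomology of
$K_u(d)$ has dimension at most $c_1$.
\item[(2)] If $d\geq u$, the projection on the term $J=\emptyset$ is a
quasi-isomorphism, and it identifies $H^i(K_u(d))$ with
$H^i(X,\Omega^j_X)$.
\item[(3)] If $d_1\geq N_1+c_1$ and $d_2\geq u_2-c_0$, then
$K_{(N_1,u_2)}(d)\to K_{(0,u_2)}(d)$ is a quasi-isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
The two vanishing assertions come from the support condition $v\geq u$. For
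the others we may drop this condition. Indeed, at a point $z$ where it
fails, some mode in $I(u)$ acts invertibly on $C_z$, and division by this
mode contracts the Koszul complex at $z$.

We compute the cohomology of the term of index $J$. After translation by
$t^{-d}$, it is the part of rotation weight
$m=m_J-\langle w_J,d\rangle$ of the residue complex of the neighbourhoods
of $X_0$, twisted by $\cO(w_J)$. We view it as a complex of flasque sheaves
on $X$. In the notation of Lemma 2.2.1, consider a level $V'\times F$, with
$V'=V\times\AA^l$ and $F$ finite. By 1.1 (3) and duality on $F$, its
residue complex in bidegree $(\bullet,j)$ is the Cousin resolution on $V'$
of the graded free module
$$
\bigoplus_b\Omega^{j+b}_{V'}\otimes_k\Hom_k(\Omega^b_F,k).
$$
An eigenvector of the rotations is supported on invariant points, since its
support is finite, and its denominators may be taken homogeneous. So the
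eigenvectors span the graded Cousin complex, which is again a resolution.
Passing to the limit, we see that the term of index $J$ is a flasque
resolution of a sheaf $\cD(w_J,m)$ on $X$, which is locally the part of
weight $m$ of the limit of the above modules.

The variables $q_{a,m}$ with $m>0$ and their differentials have positive
weight. So do the duals of the non constant monomial forms in the variables
with $m<0$. In each weight there are finitely many monomials. It follows
that $\cD(w,m)=0$ for $m<0$ and that $\cD(0,0)=\Omega^j_X$. It also follows
that the annihilators of the powers of the ideal of $X_0$ form a finite
filtration of $\cD(w,m)$ whose quotients are coherent $\cO_X$-modules. So
each $\cD(w,m)$ has finite dimensional cohomology.

The weight $m_J-\langle w_J,d\rangle$ is the sum of the integers $m-d_a$
over the symbols $f_m$ in $J$, where $f\in H^0(L_a)$. If $d\geq u$, all
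these integers are negative, which proves (2). If $d_1\geq u_1$ and
$d_2\geq u_2-c_0$, they are negative for $a=1$ and less than $c_0$ for
$a=2$. The positive ones then add up to at most $c_0^2\dim H^0(L_2)$.
After shifting the indices by $d$, the sets $J$ of non negative weight thus
belong to a finite collection independent of $d$ and $u$. This proves (1).
In (3), a symbol in $I(N_1,u_2)\setminus I(0,u_2)$ contributes less than
$-c_1$. For $c_1$ large, every $J$ containing such a symbol has negative
weight, and the assertion follows.
\end{proof}

\subsection{Classes of cycles}
Let $Q$ be $X$ or $Y$. An {\it admissible cycle} on $Q$ is an
$\FF_p$-linear combination $\zeta$ of finite points of codimension $n$ of
$Q\times S_M$, for some $M$, which are invariant under rotations and lie
above $E$. Its fundamental class is invariant. It is closed by Proposition
2.4.1 (3), and it is killed by the modes in $I(0,0)$ since $v\geq0$ on $E$.
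Multiplying it by forms on $Q$ gives a morphism from $\Omega^j_Q[-n]$ to a
complex of flasque sheaves on $Q$. Taking cohomology, and then the trace
along $Q$, we obtain maps
$$
\zeta_*:H^i(Q,\Omega^j_Q)\longrightarrow H^i(K_{(0,0)})
\longrightarrow H^i(\cN).
$$
The map $\zeta_*$ is zero in the two following cases.
\begin{enumerate}
\item[a)] The cycle $\zeta$ is a point with $v_1\geq N_1$ or $v_2\geq N_2$.
Indeed, its class then lifts to $K_{(N_1,0)}$ or to $K_{(0,N_2)}$.
\item[b)] The class $[\zeta]$ is the boundary of an invariant chain killed
by the modes in $I(0,0)$.
\end{enumerate}

For $d$ in $\square$, the graph of the projection $X_d\to X$ defines an
admissible cycle $\Gamma^X_d$ on $X$. In the same way we have $\Gamma^Y_d$
on $Y$.

\begin{prop}
There is a constant $c_2$ such that, for $0\leq i\leq n$, the map
$$
\sum_{d\in\square}\Gamma^X_{d*}:
\bigoplus_{d\in\square}H^i(X,\Omega^j_X)\longrightarrow H^i(\cN)
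$$
has a kernel of dimension at most $c_2(N_1+N_2)$.
\end{prop}

\begin{proof}
The functions $d_1^X$ and $\ell d_1^X+d_2^X$ are monotone, so their sum
increases strictly when a point of $E$ specializes to another stratum. This
sum defines a finite filtration of $\cN$. In degrees at most $n+1$, the
associated graded complex is a direct sum of complexes $\cN(d)$. By Lemma
3.2.1, their cohomology in degrees at most $n$ is as follows.

If $d_1<0$ or $d_2<-c_0$, it vanishes by (1). If $d_2\geq N_2$, it vanishes
because the two morphisms $K_{(u_1,N_2)}(d)\to K_{(u_1,0)}(d)$ are
quasi-isomorphisms, by (1) and (2). If $d_1\geq N_1+c_1$, it vanishes by
(1) and (3). We call $d$ {\it interior} if $0\leq d_1<N_1$ and
$0\leq d_2<N_2-c_0$. For interior $d$ only $K_{(0,0)}(d)$ contributes, and
the cohomology is $H^\bullet(X,\Omega^j_X)$. There remain $O(N_1+N_2)$
values of $d$, and for each of them the cohomology has bounded dimension by
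(1).

Let $d$ be interior and let $\eta$ belong to $H^\bullet(X,\Omega^j_X)$. The
class $\Gamma^X_{d*}\eta$ is represented by a cocycle in the step of the
filtration which corresponds to $d$. Since the graph maps isomorphically
onto $X_d$, the image of this cocycle in the graded complex is the class
$\eta$ in the summand $\cN(d)$. So in the spectral sequence of the
filtration, all interior classes are permanent cycles. The differentials
from degree $i-1$ to degree $i$ therefore have total rank $O(N_1+N_2)$.
This bounds the dimension of the space of relations among the classes
$\Gamma^X_{d*}\eta$ of degree $i$ with $d$ interior. As $\square$ has only
$c_0N_1$ other elements, the result follows.
\end{proof}

\section{Algebraic correspondences}
\subsection{}
We now use the stratification by the $Y_d$. The functions $d_2^Y$ and
$d_1^Y+\ell d_2^Y$ are monotone. We denote their sum by $\psi$.

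\begin{prop}
Let $\zeta$ be an admissible cycle on $X$ whose points satisfy
$d_1^Y+\ell d_2^Y\geq\ell N_2$. There are correspondences $\alpha_d$ in
${\rm CH}^n(X\times Y)$ such that
$$
\zeta_*=\sum_{d\in\square}\Gamma^Y_{d*}\circ\alpha_{d*}.
$$
\end{prop}

We first show that each term on the right is given by a cycle.

\begin{lem}
Let $d$ be in $\square$. Every class in ${\rm CH}^n(X\times Y)$ contains a
cycle $\alpha$ such that $\Gamma^Y_{d*}\circ\alpha_*=\zeta'_*$, where
$\zeta'$ is an admissible cycle on $X$ lying above the closure of $Y_d$,
and the part of $\zeta'$ above $Y_d$ is the pull-back of $\alpha$ to
$X\times Y_d$.
\end{lem}

\begin{proof}
Choose $M$ with $Y_d\subset S_M$, and let $e_0$ bound the order on $E$. For
$e\leq e_0$, let $G_e\subset Y\times\cM_{e,M}$ be the closure of the
support of $\pi_e^*[\Gamma^Y_d]$. It has pure codimension $n$ and comes
from a finite level. Stratify $X\times Y$ according to the dimension of the
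fibres of the components of the finitely many $X\times G_e$, taken at such
a level. By Chow's moving lemma we may choose $\alpha$ so that it meets
these strata properly. The inverse image of its support $|\alpha|$ in
$X\times G_e$ then has codimension at least $2n$ in
$X\times Y\times\cM_{e,M}$.

Let $\cG$ be the complex of sheaves on $X\times Y$ formed by the invariant
chains $\kappa$ on $X\times Y\times S_M$, of order at most $e_0$, which are
killed by the modes in $I(0,0)$ and are such that each $\pi_e^*\kappa$ is
supported on $X\times G_e$. These conditions are stable under $\partial$
and can be checked one point at a time, so $\cG$ is flasque. The cocycle
$[X\times\Gamma^Y_d]$ belongs to $\cG$. Its product with the class of
$\alpha$ in $H^n_{|\alpha|}(X\times Y,\Omega^n)$ is a class of degree $2n$
in the complex of sections of $\cG$ with support in $|\alpha|$. This
complex vanishes in degrees less than $2n$, so the class is represented by
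a unique cocycle.

The component of this cocycle at a point of order $e$ can be computed on a
level of $X\times Y\times\cM_{e,M}$. We embed this level locally in the
product of $X\times Y$ by a smooth scheme. By 1.1 (1) and (4), the
component is the fundamental class of the point multiplied by an
intersection multiplicity. So the cocycle is the class of an invariant
cycle. Let $\zeta'$ be the part above $E$ of its direct image in
$X\times S_M$. Above $Y_d$ it is the pull-back of $\alpha$, because
$Y_d\to Y$ is smooth.

The chains of $\cG$ lie above specializations of the generic point of
$Y_d$, which belongs to $E$. By Lemma 3.1.1, taking the part above $E$ is
therefore a morphism of complexes on $\cG$. Multiply our class by $\eta$ in
$H^i(X,\Omega^j_X)$ and take the trace along $X\times Y$. By the projection
formula we get $\Gamma^Y_{d*}\alpha_*\eta$ if we start with $X$, and
$\zeta'_*\eta$ if we start with $Y$.
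\end{proof}

\begin{proof}[Proof of Proposition 4.1.1]
We may assume that $\zeta$ is a single point, lying above a stratum $Y_d$.
We argue by descending induction on $\psi$, which is bounded on $E$. By
3.3 a) we may assume $v_1<N_1$ and $v_2<N_2$. Then $0\leq d_2=v_2<N_2$, and
the hypothesis gives $0\leq d_1\leq v_1<N_1$. So $d$ belongs to $\square$.

The point $\zeta$ comes from a level of $X\times Y_d$, and this level is an
iterated affine bundle over $X\times Y$. On it, $\zeta$ is rationally
equivalent to the pull-back of a cycle $\alpha$, which we choose as in
Lemma 4.1.2. By Theorem 1 of \cite{F-M-S-S}, an invariant cycle for an
action of $\GG_m$ which is rationally equivalent to zero is a sum of
divisors of semi-invariant rational functions on invariant subvarieties.
Let $g_s$ be such functions for the difference of our two cycles, let $z_s$
be the generic points of the subvarieties, and set
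$$
\kappa=\sum_s\dlog g_s\cdot[z_s].
$$
This chain is invariant. It is killed by the modes in $I(0,0)$, which
vanish on $Y_d$ since $d\geq0$. By Proposition 2.4.1 we have, above $E$,
$$
\partial\kappa=[\zeta]-[\zeta']-[\zeta''],
$$
where $\zeta''$ is an admissible cycle lying above specializations of
points of $Y_d$, and outside $Y_d$. The points of $\zeta''$ satisfy the
hypothesis of the proposition and have a larger value of $\psi$. By 3.3 b)
we have $\zeta_*=\Gamma^Y_{d*}\circ\alpha_*+\zeta''_*$, and we conclude by
induction.
\end{proof}

\subsection{Proof of Theorem 2.1.1}
Take $N_1=N^2$ and $N_2=N$, so that $\square$ has $r=N^3$ elements. Fix $i$
and $j$, and set $H_X=H^i(X,\Omega^j_X)$ and $H_Y=H^i(Y,\Omega^j_Y)$.

The generic arc of $X_d$ is centred in $U$, so it has $d^Y=d$. Hence
Proposition 4.1.1 applies to $\Gamma^X_d$ as soon as $d_1\geq\ell N$, that
is for all but $\ell N^2$ elements of $\square$. It shows that the sum of
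the corresponding maps $\Gamma^X_{d*}$ factors through a map to $H_Y^r$
given by a matrix of correspondences. We complete this matrix by zeros. By
Proposition 3.3.1, we obtain an $r\times r$ matrix of correspondences whose
action $H_X^r\to H_Y^r$ has rank at least
$$
r\dim H_X-O(N^2).
$$
Letting $N$ tend to infinity gives $\dim H_X\leq\dim H_Y$, and by symmetry
the two dimensions are equal.

Let $\alpha_1,\dots,\alpha_s$ be correspondences which span, over $k$, the
image of ${\rm CH}^n(X\times Y)$ in the space of maps between the total
Hodge cohomologies. Let $\Xi_1,\dots,\Xi_s$ be $r\times r$ matrices whose
entries are independent variables. The rank of
$\sum_a\alpha_{a*}\otimes\Xi_a$ on $H_X^r$ is a multiple of $r$
(\cite{I-Q-S}, \cite{D-M}). Indeed, by a theorem of Amitsur the $\Xi_a$ lie
in a division subring of the ring of $r\times r$ matrices over the field of
rational functions, and Gaussian elimination can be carried out in this
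subring. For $N$ large the rank exceeds $r(\dim H_X-1)$, by the above
estimate, so it equals $r\dim H_X$. We take $N$ so large that this holds
for all $i$ and $j$. The product $\Phi$ of the corresponding determinants
is then a non zero polynomial over $k$ in the entries of the $\Xi_a$.

Substitute for these entries suitable powers of a single variable $\tau$,
in such a way that $\Phi$ becomes a non zero polynomial $\Phi(\tau)$.
Choose a non constant monic polynomial in $\FF_p[\tau]$ prime to
$\Phi(\tau)$, and an integral matrix whose characteristic polynomial
reduces to it. Replacing $\tau$ by this matrix, we get a larger square
matrix with entries in ${\rm CH}^n(X\times Y)$. It is invertible on Hodge
cohomology, as one sees by putting the integral matrix in triangular form
over $k$. This proves (1), for a new value of $r$.

By 1.3, this matrix induces isomorphisms on de Rham cohomology, and
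isomorphisms $H^m_{\rm crys}(X/W)^r\simeq H^m_{\rm crys}(Y/W)^r$ commuting
with Frobenius. It remains to remove the exponent $r$. Consider the
category of finitely generated $W$-modules with a semilinear endomorphism.
By Fitting's lemma, an endomorphism of an indecomposable object is either
invertible or topologically nilpotent. So indecomposable objects have local
endomorphism rings, and the Krull-Schmidt theorem holds in this category.
Assertion (2) follows.\hfill$\qed$

\end{document}
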